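\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cond}{Conditions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\eps}{\epsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\uv}{\mathbf{u}}
\newcommand{\zv}{\mathbf{z}}
\newcommand{\Yv}{\mathbf{Y}}

\title[A quadric beyond Behrend's bound]{A diagonal quadric in dense variables beyond Behrend's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

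\begin{document}

\begin{abstract}
We study sets $\mathcal{A}\subset\{1,\ldots,N\}$ without non-trivial solutions to a translation invariant pair of diagonal equations of degrees one and two. If no coefficient is dominant and the coefficients form many coprime groups, we prove that $|\mathcal{A}|\ll N\exp(-(\log N)^{1-\eps})$. This is far smaller than Behrend's sets, and it applies to equations of genus one. The main tools are a covering theorem for sums of exponentially small sets in Gaussian space and an entropy inverse theorem for large spectra.
\end{abstract}

\maketitle

\section{Introduction}

How large can a set $\mathcal{A}\subset\{1,\ldots,N\}$ be if it avoids a translation invariant system of equations? The basic non-linear example is
\begin{equation}\label{sys}
\begin{split}
\lambda_1x_1^2+\ldots+\lambda_sx_s^2&=0,\\
\lambda_1x_1+\ldots+\lambda_sx_s&=0,
\end{split}
\end{equation}
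with non-zero integers $\lambda_i$ of sum zero, at least two of each sign. A solution is \emph{non-trivial} if the $x_i$ are distinct. Smith \cite{Smith} treated $s\geq9$. Keil \cite{Keil} obtained $|\mathcal{A}|\ll N(\log\log N)^{-1/15}$ for $s\geq7$ and predicted that much more is true. Henriot \cite{Hen} saved a power of $\log N$.

As Keil notes, a long arithmetic progression contains a solution. The recent quasipolynomial bounds in Szemer\'edi's theorem \cite{OAI} therefore give $|\mathcal{A}|\ll N\exp(-(\log N)^c)$ for some $c>0$ depending on the coefficients. By Behrend's construction \cite{Beh}, this route can never lead to $c>1/2$. We show that the true exponent tends to $1$ under the following conditions, in which $s_0$ is a large parameter.

\begin{cond}\ \\
(i) $\lambda_1+\ldots+\lambda_s=0$,\\
(ii) $|\lambda_1|+\ldots+|\lambda_s|\geq s_0\max_i|\lambda_i|$,\\
(iii) there are $s_0$ disjoint sets $J$ of indices with $\gcd(\lambda_i:i\in J)=1$.
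\end{cond}

\begin{thm}\label{main}
For every $\eps>0$ there is an $s_0$ with the following property. If the conditions above hold and \eqref{sys} has no non-trivial solution in $\mathcal{A}\subset\{1,\ldots,N\}$, then
\[|\mathcal{A}|\ll N\exp\big(-(\log N)^{1-\eps}\big),\]
where the implied constant depends on $\eps$ and on the coefficients.
\end{thm}

No exponent above $1$ is possible. Condition (ii) is a quantitative form of the condition on the signs: the ratio $\sum|\lambda_i|/\max|\lambda_i|$ takes its least value $2$ exactly when one coefficient has the opposite sign to all the others. Condition (iii) plays the same role at the primes. The theorem is not a power saving, and it does not reach $s=7$. Our $s_0$ is very large, and one step uses compactness, so we give no value for it.

\begin{cor}\label{cor}
Under the same conditions, the same bound holds for sets without a solution in distinct elements to $\sum\lambda_ix_i=0$, and for sets without such a solution to $\sum\lambda_ix_i^2=0$.
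\end{cor}

The linear case concerns a problem of Ruzsa \cite{Ruz}. An equation has \emph{genus one} if no non-empty proper subsum of its coefficients vanishes. For all other equations the Cauchy--Schwarz inequality gives a power saving. For \emph{convex} equations, those with ratio $2$, Behrend's construction gives solution-free sets of size $N\exp(-C\sqrt{\log N})$. Ruzsa asked what happens for the remaining equations of genus one; see \cite{HS} for recent lower bounds. The published upper bounds for them \cite{SS,KM} do not distinguish them from convex equations. Corollary \ref{cor} shows that Behrend's bound fails by a wide margin for all sufficiently balanced equations. An example of genus one is
\[b(x_1+\ldots+x_a)=a(y_1+\ldots+y_b)\]
with coprime $a,b\geq s_0$. Whether there is a solution-free set of size $N^{1-o(1)}$ remains open.

A density increment argument at density $e^{-d}$ shrinks a Bohr set of rank about $d$ some $d$ times, which is the source of the exponent $1/2$. We shrink only in directions where this pays. The price is that we have to work with a set whose relative density is still exponentially small. We solve the equation approximately inside the Bohr set by means of Theorem \ref{cover}, which builds on the solution of Talagrand's convexity problem by Hua, Song and Tudose \cite{HST}. We then make the solution exact by means of Theorem \ref{capture}, which builds on the entropy methods of Gowers, Green, Manners and Tao \cite{GGMT} and of Raghavan \cite{Rag}. The almost-periodicity theorems in \cite{San,HKL,Fei} cost rank $d^3$ or more and are too expensive for this step.

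\section{Notation and Remarks}

We write $e(x)=\exp(2\pi ix)$, $[N]=\{1,\ldots,N\}$ and $\phi(x)=(x,\binom x2)$, so that \eqref{sys} reads $\sum\lambda_i\phi(x_i)=0$. Put $\|\lambda\|=(\sum\lambda_i^2)^{1/2}$. We fix $0<\eps\leq1/2$, rename the length of the original interval $N_0$, and define
\[\log N_0=d^{1+\eps},\quad L=\log d,\quad\eta=d^{-\eps/2},\quad K=d^{\eps/1000},\quad R=\exp(L^2).\]
The parameter $d$ is large. Constants called $C$ or $c$ never depend on the coefficients, whereas $O$, $\ll$ and $o$ may do so.

The letters $G,G'$ denote standard Gaussian vectors. A vector $V$ is \emph{$\sigma$-subgaussian} if $\E e^{\langle u,V\rangle}\leq e^{\sigma^2|u|^2/2}$ for all $u$; in particular it is centred. Entropy and mutual information are $\HH$ and $\II$. For two laws $\nu,\omega$ and variables $w,z$, which may involve independent noise, $\DD_{\nu\|\omega}(w|z)$ is the $\nu$-average of the relative entropy of the two conditional laws of $w$ given $z$. We write a dot for $w$ if it is the whole sample point, and $\DD_{\nu\|\omega}$ for the plain relative entropy.

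The \emph{height} of $\alpha\in\T^2$ is
\[\hgt(\alpha)=\min_{q,a_1,a_2}q\big(1+N|\alpha_1-a_1/q|+N^2|\alpha_2-a_2/q|\big).\]
It satisfies $\hgt(\alpha+\alpha')\leq\hgt(\alpha)\hgt(\alpha')$ and $\hgt(k\alpha)\leq|k|\hgt(\alpha)$ for $k\neq0$.

Our Bohr sets are Euclidean. A \emph{frame} consists of
\begin{itemize}
\item a progression $a+q[N]\subset[N_0]$, with $A=\{x\in[N]:a+qx\in\mathcal{A}\}$,
\item a lattice $\Lambda\subset\R^n$, $n\leq d^4$, without non-zero vectors shorter than $R$,
\item a homomorphism $\psi:\Z^2\to\R^n/\Lambda$ and a centre $t\in\R^n/\Lambda$.
\end{itemize}
By condition (i) it suffices to solve \eqref{sys} in $A$. We write $\|\cdot\|$ for the distance to zero on the torus, and $\vol(\rho)$ for the Haar probability of a ball of radius $\rho$. For $\xi$ in the dual lattice $\Lambda^*$ define $\alpha(\xi)\in\T^2$ by $\alpha(\xi)\cdot z=\langle\xi,\psi z\rangle$. Let
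\[\Omega=\{(x,\theta,g)\in[N]\times\R^n\times\R^n:\theta\equiv\psi\phi(x)-t\bmod\Lambda\},\]
and let $\omega$ be the probability measure on $\Omega$ with weight $e^{-(|\theta|^2+|g|^2)/2}$. For a fixed small $\rho_*$ we put $y=\theta+\rho_*g$. A \emph{refinement} is a map
\[\zeta=\big(R\alpha_1\cdot\phi(x),\ldots,R\alpha_k\cdot\phi(x),M\theta\big)\in(\R/R\Z)^k\times\R^n\]
with $\alpha_j\in\T^2$ and a matrix $M$. Its \emph{size} is $r=1+k+\tr M^TM$.

The following statement replaces the density increment. It is proved in Appendix~\ref{AppB}.

\begin{prop}\label{reg}
Let $|\mathcal{A}|\geq e^{-d}N_0$, let $d^{-C}\leq\rho_*\leq d^{-10}$, and let $\mathcal{R}\subset[d^{-C},1]$ have at most $C$ elements. There are a frame and a probability measure $\mu$ on $\Omega\cap\{x\in A\}$ with the following properties, where $C_0$ depends only on $|\mathcal{R}|$.

(a) $N\geq N_0^{1/2}$, and $n$, $\log\det\Lambda$, $\DD_{\mu\|\omega}$ and $\log\#\{\xi\in\Lambda^*:|\xi|\leq R^2\}$ are at most $d^{1+2\eps/3}$.

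(b) For $Q\geq1$, at most $Q^{1/L^2}$ vectors $\xi\in\Lambda^*$ have $|\xi|\leq R$ and $\hgt(\alpha(\xi))\leq Q$.

(c) $|\E_\mu\theta|\leq d^{-4}$, and $\theta-\E_\mu\theta$ is $C_0$-subgaussian under $\mu$.

(d) Let $\zeta$ be a refinement of size $r\leq d^3$. Then
\begin{equation}\label{reg1}
\DD_{\mu\|\omega}(\zeta+\rho G'\,|\,\theta+\rho G)\leq\eta r\qquad(\rho\in\mathcal{R}).
\end{equation}
If $\mu$ and $\omega$ are extended by an independent standard Gaussian $g'$, then every law $\nu$ on the extended space satisfies
\begin{equation}\label{reg2}
\DD_{\nu\|\omega}(\zeta+\rho_*g'\,|\,y)\leq\eta r+C_0\DD_{\nu\|\mu}.
\end{equation}
\end{prop}

The two main tools do not refer to the system \eqref{sys}.

\begin{thm}\label{cover}
For every $k$ there is a $q=q(\eps,k)$ as follows. Let $Y$ be a $\sigma$-subgaussian vector in $\R^n$, where $\sigma\geq1$ and $n\leq d^2$. Suppose that for $\rho=K^{-i}$, $0\leq i\leq k+2$, the density $F_\rho$ of $Y+\rho G$ with respect to some Gaussian measure of covariance $(1+\rho^2)I$ satisfies
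\begin{equation}\label{fisher}
\E\langle u,\nabla\log F_\rho(Y+\rho G)\rangle^2\leq9\eta\rho^{-2}\qquad(|u|=1).
\end{equation}
Let $\PP(Y\in\mathcal{Y})=1-o(1)$ and $\sum_{i\in J}|\lambda_i|\geq q\sigma\|\lambda\|$, and let $V$ be $\sigma\|\lambda\|$-subgaussian. Then, with probability $1-o(1)$, every point within distance $2$ of $V$ is within distance $d^3K^{-k}$ of $\sum_{i\in J}\lambda_i\mathcal{Y}$.
\end{thm}

Write $\langle\Gamma\rangle$ for the set of combinations of $\Gamma$ with coefficients $0,\pm1$, and $jE$ for the $j$-fold sumset of $E$.

\begin{thm}\label{capture}
For $0<\delta<1/2$ there is a $C$ as follows. Let $\Xi$ be an abelian group with $\log|\Xi|\leq d^2$, and let $0\in E=-E\subset\Xi$. Let $m$ be a power of two and $m\leq D\leq d^3$. Suppose that independent $\xi_1,\ldots,\xi_m$ with law $p$ satisfy $\PP(\xi_1+\ldots+\xi_m\in E)\geq e^{-D}$. Then there is a set $\Gamma$ with
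\[|\Gamma|\leq Cm^CD^{1+2\delta}\qquad\text{and}\qquad p\big(\langle\Gamma\rangle+\lceil d^C\rceil E\big)\geq\exp(-CDm^{-9/10}).\]
\end{thm}

Sections \ref{sec-cap}, \ref{sec-lem}--\ref{sec-dec} and \ref{sec-sol} can be read separately, and each has some notation of its own.

\section{Proof of Theorem \ref{main}}

Call a set $J$ of indices \emph{coprime} if $\gcd(\lambda_i:i\in J)=1$. Given a frame as in Proposition \ref{reg} and fixed intervals $I_i\subset(0,1)$, put
\[\Sigma_J=\sum_{i\in J}\lambda_i\phi(A\cap NI_i).\]
Call $J$ \emph{covering} if the following holds for all such intervals and all $C_0\|\lambda\|$-subgaussian $V$. With probability $1-o(1)$, for every $v$ with $|v-V|\leq1$ there is a $z\in\Sigma_J$ with $\|\psi z-\sum_{i\in J}\lambda_it-v\|\leq\rho_0$.

Proposition \ref{solve} supplies $\rho_*$ and $\rho_0$, which are negative powers of $d$, and a number $q_0=q_0(\eps,C_0)$. It produces a non-trivial solution as soon as $[s]$ is partitioned into $q_0$ coprime and $q_0$ covering sets. We assume it for now.

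\begin{proof}[Proof of Theorem \ref{main}]
Since $d\geq(\log N_0)^{1-\eps}$, it is enough to find a solution when $|\mathcal{A}|\geq e^{-d}N_0$. Choose $k=k(\eps)$ with $d^4K^{-k}\leq\rho_0$ and apply Proposition \ref{reg} with $\mathcal{R}=\{K^{-i}:0\leq i\leq k+2\}$. Let $Y=\theta-\E_\mu\theta$ under $\mu$.

We check \eqref{fisher}. Put $z=\theta+\rho G$ and $w=\langle u,\theta+\rho G'\rangle$. By Lemma \ref{poisson}(ii), the $\omega$-density of $w$ given $z$ is $1+O(d^{-20})$ times a Gaussian density with mean $\langle u,z\rangle/(1+\rho^2)$ and variance at most $2\rho^2$. Let $F_\rho$ be the density of the $\mu$-law of $z$ with respect to $N(0,(1+\rho^2)I)$. Then
\[\rho^2\nabla\log F_\rho(z)=\E_\mu[\theta|z]-z/(1+\rho^2).\]
The relative entropy with respect to a Gaussian is at least the squared difference of the means divided by twice the variance. So \eqref{reg1} with $M=uu^T$ gives \eqref{fisher}.

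Next use \eqref{reg1} with $\rho=K^{-k}$ and the single character $(1/(4N),0)$. By Pinsker's inequality and Lemma \ref{poisson}(ii), $x/N$ is asymptotically uniform under $\mu$ given most values of $\theta+\rho G$. Hence, with probability $1-o(1)$, there is for each $i$ a point $(x',\theta',g')\in\Omega$ with $x'\in A\cap NI_i$ and $|\theta'-\theta|\leq d^2K^{-k}$. Let $\mathcal{Y}$ be the set of the corresponding values of $Y$. Theorem \ref{cover} now shows that every $J$ with $\sum_J|\lambda_i|\geq qC_0\|\lambda\|$ is covering.

Among the $s_0$ sets in condition (iii) take the $q_0$ with the smallest weight $\sum_J|\lambda_i|$. For large $s_0$ they carry at most half of the total weight. By (ii), the other indices can be split into $q_0$ sets, each of weight at least
\[\frac1{4q_0}\sum_{i\leq s}|\lambda_i|\geq\frac{\sqrt{s_0}}{4q_0}\|\lambda\|.\]
These are covering if $s_0$ is large in terms of $\eps$, and Proposition \ref{solve} applies.
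\end{proof}

\section{A general theorem for large spectra}\label{sec-cap}

This section proves Theorem \ref{capture}. The point is that entropy is additive on sums of nearly independent variables, once we work modulo variables whose iterated sums grow slowly. To our recollection a statement of this type in $\mathbb{F}_2^n$ was deduced from \cite{GGMT} by A.~Cohen. The argument below needs no torsion.

Write $Y^{[n]}$ for a sum of $n$ independent copies of $Y$. For $S$ independent of $Y$ put $\kappa(Y;S)=\HH(Y+S)-\HH(S)=\II(Y;Y+S)$. This is concave in the law of $Y$, and it does not increase when an independent variable is added to $S$. For independent variables
\[\kappa(Y+Y';S)=\kappa(Y;S)+\kappa(Y';S+Y),\]
and so $n\kappa(Y;Y^{[n]}+S)\leq\kappa(Y^{[n]};S)$. Fix a symmetric variable $U$ and a power of two $n^*$. For an integer $\tau\geq1$ define
\[\|Y\|_\tau=\sum_{n=1,2,4,\ldots,n^*}n^{-\delta}\kappa(Y^{[n]};U^{[n\tau]}).\]
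Let $\|Y\|_{\tau,w}$ be the average of $\|\cdot\|_\tau$ over the conditional laws $Y_w$ of $Y$ given $w$. For arbitrarily dependent variables we have
\begin{equation}\label{norm}
\|Y\pm Y'\|_{\tau+\tau',w}\leq\|Y\|_{\tau,w}+\|Y'\|_{\tau',w},\qquad\|Y\|_{\tau,(w,w')}\leq2\|Y\|_{\tau,w}.
\end{equation}
The first inequality is data processing. The second follows on averaging
\begin{equation}\label{kv}
\kappa(Y_{w'}^{[n]};S)\leq\kappa(S';S)+n\kappa(Y_{w'};S'+S)
\end{equation}
with $S'=Y^{[n]}$. We say that $X$ is \emph{$(\tau,M,H)$-simple over $w$} if some $\bar X$, on an extension of the probability space, has $\|X-\bar X\|_{\tau,w}\leq M$ and $\II(X;\bar X|w)\leq H$.

\begin{lem}\label{halve}
There is a power of two $k=k(\delta)$ as follows. Let $M\geq H\geq k$, and let $X_1,\ldots,X_k$ be exchangeable given $w$ with
\[\sum_i\HH(X_i|w)-\HH(X_1,\ldots,X_k|w)\leq H/k.\]
If $X_1+X_2$ is $(\tau,M,H)$-simple over $w$, then $X_1$ is $(k\tau,kM,0.53H)$-simple over $(w,X_2,\ldots,X_k)$.
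\end{lem}

\begin{proof}[Proof of Theorem \ref{capture}]
Some translate of $E$ has measure at least $e^{-D}$, so we may assume $m\geq16k$. Put $M=k^{1+\log_2m}D$ and let $n=n^*$ be the least power of two with $n^{1-\delta}\geq100M$. By the pigeonhole principle $|(j+n)E|\leq2|jE|$ for some $j\leq2nd^2$. Let $U$ be uniform on $jE$. Then $\|Y\|_1\leq C$ for all $Y$ with values in $E$, and we may suppose $k\geq C$.

Condition $(\xi_i)$ on the event that the sum lies in $E$. The new law is exchangeable and has relative entropy at most $D$. The relative entropy of $\xi_i$ given $\xi_1,\ldots,\xi_{i-1}$, with respect to $p$, increases with $i$. It is therefore at most $4D/m$ for $i\leq3m/4$.

A sum of $m/(4k)$ terms is $(1,kD,kD)$-simple: take for $\bar X$ minus the sum of the other terms. Apply Lemma \ref{halve} to sums over disjoint blocks of length $m/(8k),m/(16k),\ldots,1$, each time adding the terms of $k-1$ blocks to $w$. Thus $w$ never has more than $m/4$ terms. For blocks of length $b$ the left side of the hypothesis is at most $4Dkb/m$. This is at most $H/k$ at the start, and it decreases faster than $H$.

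We end with a single term $\xi=\bar\xi+Y$, where $\II(\xi;\bar\xi|w)\leq CDm^{-9/10}$ and $\|Y\|_{\tau,w}\leq M$ with $\tau\leq m^C$. Given $w$, take independent copies $Y_i^0,Y_i^1$ ($i\leq n$) of $Y$ and random bits $b_i$. Given these copies, $\sum Y_i^{b_i}+U^{[n\tau]}$ carries on average at most $n^\delta M\leq n/100$ information about the bits. It determines $b_i$ unless $Y_i^0\in\langle\Gamma\rangle+2n\tau jE$, where $\Gamma$ consists of the other $2n-1$ copies. So for a suitable $\Gamma=\Gamma_w$ we have $\xi\in\bar\xi+\langle\Gamma\rangle+2n\tau jE$ with probability at least $3/4$.

The law of $\xi$ given $(\bar\xi,w)$ has average relative entropy at most $CDm^{-9/10}$ with respect to $p$. Hence one of these sets has $p$-measure at least $\exp(-CDm^{-9/10})$. Finally add $\bar\xi$ to $\Gamma$.
\end{proof}

Suppose that Lemma \ref{halve} fails. Take counterexamples with $k\to\infty$ and a non-principal ultrafilter. From now on a random variable is a sequence of variables, one for each counterexample, and $\sH,\sI$ are the limits of $\HH/H,\II/H$. Call $Y$ \emph{small over $w$} if $\|Y\|_{C\tau,w}\leq CM$ along the ultrafilter for some $C$. By \eqref{norm}, smallness survives sums, differences and further conditioning. A \emph{rounding} of $X$ over $w$ is an $\bar X$ with $X-\bar X$ small. Define $h_w(X)=\inf\sH(\bar X|w)$, the infimum being over all roundings. We need three facts.

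(R1) $h_{w,w'}(X)\leq h_w(X)$, with equality if $w'$ and $X$ are independent given $w$. For the equality choose, for each $w$, a value of $w'$ at which $\HH(\bar X)+\gamma\frac HM\|X-\bar X\|_{C\tau}$ is at most its average, and let $\gamma\to0$.

(R2) $h_w(X)\leq\sI(X;X'|w)$ for every rounding $X'$. Indeed, by the strong functional representation lemma \cite{LE} there is a $w'$, independent of $X$ given $w$, with $\HH(X'|w,w')\leq I+\log(I+1)+C$, where $I=\II(X;X'|w)$. Now use (R1).

(R3) Call $\bar X$ \emph{$\gamma$-tight} if $\sH(\bar X|w)\leq h_w(X)+\gamma$. Then $\sH(\bar X|X',w)\leq\gamma$ for every other rounding $X'$. This is (R2) for $\bar X$.

Tight roundings are always generated from $(X,w)$ with fresh randomness. We omit errors $O(\gamma)$, as $\gamma$ is sent to zero last. The next proof combines Tao's entropic Balog--Szemer\'edi--Gowers argument \cite{Tao} with a relative form of Raghavan's minimisation \cite[Section 3]{Rag}.

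\begin{lem}\label{pfr}
There are $c,C>0$, depending on $\delta$, such that $h_w(X)=h_w(X')<\infty$ implies
\[h_{w,X'}(X)\leq(1-c)h_w(X+X')+C\,\sI(X;X'|w).\]
\end{lem}

\begin{proof}
We suppress $w$. Put $h=h(X)$, $s=h(X+X')$, $\iota=\sI(X;X')$ and $e=s-h+2\iota$. By (R2) we have $h\leq s+\iota$, so $e\geq\iota$. By (R1) we may replace $X,X'$ by tight roundings.

Form a Markov chain $A,P,Q,B$ in which $(A,P)$, $(Q,P)$ and $(Q,B)$ have the law of $(X,X')$. Let $Z_1,Z_2,Z_3$ be tight roundings of the sums of these three pairs, and $Z$ one of $A+B$. By (R3), $Z$ is determined by $(A,B)$ and also by $(Z_1,Z_2,Z_3)$, while both together determine $P$ and $Q$. Submodularity gives $\sH(Z)+4h-3\iota\leq2h+3s$, and so $\sH(Z)\leq h+3e$.

Given $v=(P,Q)$, the variables $A,B$ are independent and have entropy at least $h-\iota$. Put $1+\beta=2^{\delta/2}$. For each value of $v$ choose independent randomised functions $a$ of $A$ and $b$ of $B$ which minimise
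\begin{equation}\label{tau}
\HH(Z|a,b)-\tfrac{1+\beta}2\big(\HH(A|a)+\HH(B|b)\big)
\end{equation}
to within $1/n^*$. By (R3), $\sH(Z|v,a,b)$ is at least $\sH(A|v,a)$ and at least $\sH(B|v,b)$. A comparison with constant $a,b$ therefore gives $\sH(B|v,b)\geq h-Ce$.

We claim that $B$ is small over $(v,b)$. Fix $v$ and put $W=A+B$ and $Y=W-Z$. Let $S_n=Y^{[n]}+U^{[n\tau']}$, where $\tau'=C\tau$ witnesses the smallness of $Y$, and let $u_n=\kappa(Y^{[n]};U^{[n\tau']})$. In the following entropies each copy of $A$, $B$ or $W$ is conditioned on its own copy of $a,b$. Let $S,S'$ be independent copies of $W^{[j]}+S_n$, and adjoin $A+S$ to $a$ and $B+S'$ to $b$. This lowers $\HH(Z|a,b)$ by at least $\kappa(W;S+S')-\kappa(Y;S+S')$. It lowers $\HH(A|a)+\HH(B|b)$ by
\[\kappa(A;S)+\kappa(B;S)\leq\kappa(W;W^{[j-1]}+S_n).\]
The minimality in \eqref{tau} now implies
\[\kappa(W;W^{[2j]}+S_{2n})\leq\tfrac{1+\beta}2\kappa(W;W^{[j-1]}+S_n)+(u_n+1)/n.\]
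Sum over $1\leq j\leq n$. For $f_n=\kappa(W^{[n]};S_n)$ we obtain
\[f_{2n}\leq(1+\beta)f_n+2\HH(W)+2u_n+2,\]
and hence $\sum n^{-\delta}f_n\leq C(\HH(W)+\|Y\|_{\tau'}+1)$. By \eqref{kv} with $S'=W^{[n]}+Y^{[n]}$, the average of $\kappa(B_b^{[n]};U^{[n\tau']})$ is at most $u_n+2f_n$. As $M\geq H$, the claim follows.

So $Z$ is a rounding of $A$ over $(v,b)$. By (R1), (R2) and (R3),
\[h_{X'}(X)=h_{v,b}(A)\leq\sH(Z)-\sH(Z|A,v,b)\leq\sH(Z)-\sH(B|v,b)\leq Ce.\]
Add $C$ times the inequality $h_{X'}(X)\leq h$ to finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{halve}]
In the limit we have exchangeable $X_1,X_2,\ldots$, and $\sI$ vanishes between disjoint finite sets of them, also given other such sets. A \emph{form} is an integer combination of finitely many $X_i$. For a list $\Yv$ of forms let $h(\Yv)$ be the infimum of $\sH(\bar\Yv|w,v)$ over finite lists $v$ of other $X_i$ and roundings over $(w,v)$.

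For finitely many forms we can choose one $v$ and roundings which nearly attain this infimum for each single form. By (R3) they nearly attain it for every sublist as well. So $h$ obeys the Shannon inequalities, it is additive on lists in disjoint variables, and a list determines its integer combinations. We write $h(\Yv|\uv)=h(\Yv,\uv)-h(\uv)$. The counterexamples give $0.53\leq h(X_1)\leq h(X_1+X_2)\leq1$.

Let a prime denote a copy in new variables, and put
\[\Phi(\Yv|\uv)=h(\Yv\,|\,\Yv+\Yv',\uv,\uv'),\qquad q=\sup\frac{\Phi(Y|\uv)}{h(Y|\uv)},\]
where $Y$ is a single form with $h(Y|\uv)>0$. Since $\Phi(X_1)=2h(X_1)-h(X_1+X_2)>0$, we have $0<q\leq1$. The chain rule gives $\Phi(\Yv|\uv)\leq qh(\Yv|\uv)$ for lists.

Let $r$ be a large power of two and $\gamma'$ small in terms of $r$ and $q$. Take a pair with ratio at least $q-2^{-r}\gamma'$, and copies $(Y_\sigma,\uv_\sigma)$ of it for $\sigma\in\{0,1\}^r$. Let $\uv$ collect the $\uv_\sigma$ and put
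\[S=\sum_\sigma Y_\sigma,\qquad Z_a=\sum_{\sigma_a=1}Y_\sigma,\qquad h_0=h(Z_1|\uv)>0.\]
Let $\Yv$ be any list of these copies, and let $\zv,Z$ be integer combinations of it. Expand $\Phi(\Yv|\uv)$ by the chain rule in the order $\zv,Z,\Yv$, and bound the first and last terms by means of $q$. This gives
\begin{equation}\label{tight}
h(Z\,|\,\zv,\Yv+\Yv',\uv,\uv')\geq qh(Z|\zv,\uv)-\gamma'h_0.
\end{equation}

First let $\Yv,\Yv'$ be the two halves $\sigma_a=1$ and $\sigma_a=0$ of the cube. Then $\Yv+\Yv'$ determines $S$ and all $Z_b$ with $b\neq a$. So
\begin{equation}\label{indep}
(q-\gamma')h_0\leq h(Z_a\,|\,S,(Z_b)_{b\neq a},\uv)\leq h(Z_a|S,\uv)\leq qh_0.
\end{equation}
Next let $\Yv$ be the whole cube and $\zv=(S,Z_2,\ldots,Z_r)$. Then \eqref{tight} and \eqref{indep} give
\begin{equation}\label{fibre}
\Phi(Z_1|\zv,\uv)\geq(q^2-2\gamma')h_0.
\end{equation}

By \eqref{indep} the $Z_a$ are nearly independent given $(S,\uv)$. But their sum has small entropy. It equals $\sum|\sigma|Y_\sigma$, and the binary expansion of $|\sigma|$ writes it as a combination of $1+\log_2r$ subsums of $S$. Each subsum has $h(\cdot|\uv)\leq h(S|\uv)\leq2h_0$.

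Choose $v$ and nearly optimal roundings of all forms involved, symmetrically under permutations of the $r$ coordinates. Apply Lemma \ref{pfr} over $(w,v,\bar S,\bar\uv)$ to the two halves of $\bar Z_1+\ldots+\bar Z_r$, then condition on the terms of the second half, and repeat. After $\log_2r$ steps,
\[h_{w,v,\bar\zv,\bar\uv}(Z_1)\leq2(1+\log_2r)(1-c)^{\log_2r}h_0+Cr\gamma'h_0<q^2h_0/2.\]
The same holds for the primed cube. So $Z_1'$ has a rounding $B$ over $w^*=(w,v,\bar\zv',\bar\uv')$ with $\sH(B|w^*)\leq q^2h_0/2$, and $\overline{Z_1+Z_1'}-B$ is a rounding of $Z_1$ over $w^*$. Now $w^*$ is generated by variables which do not occur in $Z_1$. By (R1) and the definition of $h$, the rounding $\bar Z_1$ is still tight over $w^*$. Hence (R3) gives
\[\sH(\bar Z_1\,|\,\overline{Z_1+Z_1'},w^*)\leq q^2h_0/2,\]
which contradicts \eqref{fibre}.
\end{proof}

\section{Lemmata}\label{sec-lem}

We prepare the proof of Theorem \ref{cover}. All vectors lie in $\R^m$ with $m\leq d^2$. Write $X\preceq V$ if $\E f(X)\leq\E f(V)$ for all convex $f$. If $X\preceq aV$ and $X'\preceq a'V$ with $a,a'>0$, then $X+X'\preceq(a+a')V$ for any coupling. A \emph{$\sigma$-cell} is a centred vector whose density is $e^{-|v|^2/2\sigma^2}$ times a log-concave function. It is $\sigma$-subgaussian. We quote four results.

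\begin{lem}\label{quote}
(i) A $\sigma$-subgaussian vector is a sum of three possibly dependent vectors, each with the law of $C\sigma G$.

(ii) Let $V$ be a $\sigma$-cell and $h\preceq V$. There are a function $\bar h$ of $h$, arbitrarily close to $h$ in $L^2$, and a coupling such that $V-\bar h$ is a $\sigma$-cell given $h$.

(iii) If $V$ is centred and log-concave with covariance $\Sigma$, then $\E\|V\|$ and $\E\|\Sigma^{1/2}G\|$ agree up to a factor $CL$ for every gauge, that is, for every non-negative, convex, positively homogeneous function $\|\cdot\|$.

(iv) A $\sigma$-cell has a Stein kernel: there is a symmetric matrix function $0\leq T\leq\sigma^2I$ with $\E\,Vf(V)=\E\,T(V)\nabla f(V)$ for test functions $f$. In particular $\E T(V)=\Sigma$.
\end{lem}

\begin{proof}
Part (i) is \cite[Corollary 1.2]{HST}, which uses van Handel's subgaussian comparison theorem. Part (ii) is \cite[Proposition 3.3]{HST}, applied to a slightly shrunk, finitely valued conditional expectation of $h$. Part (iii) is due to Eldan and Lehec and to Bizeul and Klartag; see \cite[Corollary 1.6]{BK}. Part (iv) is due to Fathi \cite[Section 2]{Fat}.
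\end{proof}

\begin{lem}\label{trunc}
Let $X$ be symmetric and $V$ centred, with $\E\|X\|\leq\E\|V\|$ for all gauges. For $0<p<1$ there is an $X'$, equal to $X$ with probability at least $1-p$ and to zero otherwise, which is symmetric and satisfies $\frac p4X'\preceq V$.
\end{lem}

\begin{proof}
Let $f\geq0$ be convex and Lipschitz with $f(0)=0$, and let $a>\E f(V)$. The gauge of $\{f\leq a\}$ is at most $1+f/a$, so $\E\|X\|\leq2$. The indicator $k$ of $\{\|\pm x\|\leq4/p\}$ therefore satisfies $\E k(X)\geq1-p$ and $\E k(X)f(pX/4)\leq a$. The even functions $0\leq k\leq1$ with $\E k(X)\geq1-p$ form a weak-$*$ compact convex set. By the minimax theorem one of them has $\E k(X)f(pX/4)\leq\E f(V)$ for all $f$. Keep $X$ with probability $k(X)$.
\end{proof}

Let $\gamma_\tau=N(0,\tau I)$ and $D_\tau(S)=\inf_z\log(1/\gamma_\tau(S-z))$. We need differences of elements of $S$ which are dominated by a given cell but have nearly the same variance. We obtain them as displacements of a stationary motion, in the spirit of the Lyons--Zheng decomposition.

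Let $V$ be a $\sigma$-cell with covariance $\Sigma$ whose Stein kernel is smooth and positive definite. Adding an arbitrarily small Gaussian achieves this, and we ignore such perturbations. Let $0<a\leq\tau\leq1$, $0<\rho,\beta\leq1$ and $\gamma_\tau(S)=e^{-D}$. In the \emph{free model} $g\sim\gamma_{\tau-a}$, $u\sim\gamma_a$ and $e\sim N(0,\rho^2\Sigma)$ are independent, and $X=u+e$. The \emph{true model} is the free one conditioned on $g+u\in S$. In either model let $\xi(g,X)$ be the gradient of the log-density of $X$ given $g$. Start from $X_0=X$ and an independent $V_0\sim V$ and solve
\begin{equation}\label{sde}
dX_t=V_t\,dt,\qquad dV_t=\big(T(V_t)\xi(g,X_t)-\beta V_t\big)dt+\sqrt{2\beta T(V_t)}\,dW_t.
\end{equation}
For $i=0,1$ draw $e_i$ from the conditional law of $e$ given $(g,X_i)$. Put $x_i=g+X_i-e_i$ and
\[h=x_1-x_0=\int_0^1V_t\,dt+e_0-e_1.\]

\begin{lem}\label{flow}
In both models $(g,X_t,V_t)$ is stationary and $e_i\sim N(0,\rho^2\Sigma)$. In the true model $x_0,x_1\in S$ and
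\[\xi=-(aI+\rho^2\Sigma)^{-1}X+b,\qquad\E\langle\Sigma b,b\rangle\leq2D/\rho^2.\]
The relative entropy of the whole true construction with respect to the free one is at most $3D/(\beta\rho^2)$.
\end{lem}

\begin{proof}
The coefficients of \eqref{sde} are smooth and grow at most linearly. If $p$ is the density of $V$, the Stein identity says $\operatorname{div}(Tp)=-vp$. It follows that the product of the two initial densities solves the stationary Fokker--Planck equation. The conditioning does not involve $e$. This proves the first assertions.

We have $\xi=-(\rho^2\Sigma)^{-1}\E[e|g,X]$. So $\rho^2\Sigma b$ is the difference of the conditional means of $e$ in the two models. The free conditional law is Gaussian with covariance at most $\rho^2\Sigma$, and the true one has average relative entropy at most $D$. This bounds $b$.

The variables $(g,X_0,e_0)$ contribute $D$ to the relative entropy, and $e_1$ at most $D$. By Girsanov's theorem the path contributes at most $\E\langle Tb,b\rangle/4\beta$. This equals $\E\langle\Sigma b,b\rangle/4\beta$, since $V_t$ is independent of $(g,X_t)$.
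\end{proof}

\section{Decomposition of a Gaussian and proof of Theorem \ref{cover}}\label{sec-dec}

Theorem \ref{cover} follows by iteration from the next proposition. We give this deduction first.

\begin{prop}\label{decomp}
There is an absolute constant $q$ as follows. Let $S_1,\ldots,S_q\subset\R^m$ satisfy $D_1(S_i)\leq md^{-\eps/4}$. Up to an error of arbitrarily small $L^2$-norm, a standard Gaussian vector can be written as $\sum_{i\leq q}(h_i+V_i)$, where $h_i\in S_i-S_i$ with probability $1-o(1)$, the vector $V_i$ is a mixture of log-concave $1$-subgaussian vectors, and $\E|V_i|^2\leq mK^{-6}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{cover}]
Let $Y_i$ be independent copies of $Y$. For a set $J'$ of indices put $T(J')=\sum_{J'}\lambda_iY_i$. Let $\mathcal{S}(J')$ be the neighbourhood of radius $|J'|\,\|\lambda\|d^2K^{-k}$ of $\sum_{J'}\lambda_i\mathcal{Y}-T(J')$. We say that $J'$ \emph{absorbs} $V$ if a copy of $V$ independent of these $Y_i$ lies in $\mathcal{S}(J')$ with probability $1-o(1)$. If disjoint sets absorb $V$ and $V'$, then their union absorbs $V+V'$ for every coupling.

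We claim that for $0\leq i\leq k$ and $0\leq j\leq2+2000/\eps$ there is a number $q(i,j)$, independent of the coefficients, with the following property.
\begin{quote}
Any $q(i,j)$ indices whose coefficients have modulus at least $\lambda_*$ absorb, uniformly, all $\lambda_*K^{-i}$-subgaussian vectors with values in a subspace $U$ of dimension $m<K^j$.
\end{quote}
This is clear for $i=k$ and for $j=0$. Assume it for $(i,j-1)$, and for $i+1$ and all $j$. Rescale so that $\lambda_*=1$ and put $\tau=K^{-i}$, $\rho=\tau K^{-2}$. By Lemma \ref{quote}(i) it suffices to absorb $\frac\tau2G_U$, where $G_U$ is standard Gaussian in $U$.

Take two indices, say $1$ and $2$, and put $u=\lambda_1(Y_1+\rho G)$ and $z=u+\lambda_2(Y_2+\rho G')$. Take further index sets $J_1,J_2,J_3$ which absorb $\lambda_1\rho G$, $\lambda_2\rho G'$ and minus their sum. Given $z$, the density of $u$ is proportional to $F_\rho(u/\lambda_1)F_\rho((z-u)/\lambda_2)$ times an isotropic Gaussian of variance at least $1/2$. Condition also on the component of $u$ orthogonal to $U$, and on an observation of the other component with Gaussian noise which reduces this variance to $\tau^2/4$. By the Gaussian logarithmic Sobolev inequality and \eqref{fisher}, the resulting law on a translate of $U$ has average relative entropy at most $C\eta K^4m$ with respect to its Gaussian factor.

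With probability $1-o(1)$ this law gives mass $1-o(1)$ to the set $S$ of those $u$ in the translate for which
\[u\in\lambda_1\mathcal{Y}+\mathcal{S}(J_1)\quad\text{and}\quad z-u\in\lambda_2\mathcal{Y}+\mathcal{S}(J_2).\]
Since $z+(u-u')=u+(z-u')$, we have $S-S\subset\mathcal{S}(\{1,2\}\cup J_1\cup J_2\cup J_3)$ with probability $1-o(1)$.

If $m\leq d^{\eps/3}$, then $S$ has Gaussian measure $1-o(1)$. As $G_U$ is a difference of two standard Gaussians, we are done. Otherwise $S$ has Gaussian measure at least $\exp(-md^{-\eps/4})$ with probability $1-o(1)$. We construct $q$ such sets from disjoint indices and apply Proposition \ref{decomp} in $U$ at scale $\tau/2$.

It remains to absorb the vectors $\frac\tau2V_i$ with new indices. Condition on the mixture component. With probability $1-o(1)$ its covariance has trace at most $mK^{-5}$. The eigenvalues above $K^{-4}$ then span a space $U'$ of dimension at most $m/K$, and the projection to $U'$ is absorbed by the case $(i,j-1)$. The other projection is log-concave with covariance at most $K^{-4}I$. Give it a random sign. By Lemmata \ref{quote}(iii) and \ref{trunc} it then agrees with a $K^{-1}$-subgaussian vector with probability $1-o(1)$. It is absorbed by the case $i+1$, and removing the sign at most doubles the probability of failure. The claim follows.

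Let $q'$ be the number in the claim for $i=0$ and the largest $j$. Sort a set $J'$ by the size of the coefficients and cut it into groups of $q'$. The smallest moduli in the groups add up to at least $\sum_{J'}|\lambda_i|/q'-\|\lambda\|$. So $J'$ absorbs every vector which is subgaussian with this constant.

Split $J$ into four parts of nearly equal weight. For large $q$ each part absorbs all $3\sigma\|\lambda\|$-subgaussian vectors. If $J_1$ absorbs $V'-T(J_2)$ and $J_2$ absorbs $-T(J_1)$, then $V'$ is close to $\sum_{J_1\cup J_2}\lambda_i\mathcal{Y}$. Use this with $V'=V+G$ for two of the parts, and with $V'=-G$ for the other two. The second statement holds with probability $1-o(1)$ also for $v-G$, uniformly in $|v|\leq2$. Finally $V+v=(V+G)+(v-G)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decomp}]
Each set is used many times. After choosing $h$ we replace $S$ by $S\cap(S-h)$. As long as the set stays non-empty, the sum of all chosen $h$ lies in the original difference set. Put $D=md^{-\eps/4}$.

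\emph{Step 1: from a constant to a logarithmic scale.} Let $L^{-3}\leq\sigma_0\leq1/2$, $j=\lceil\sqrt L\rceil$ and $\sigma=\sigma_0/\sqrt j$. Apply Lemma \ref{flow} to the current set, of measure $e^{-D'}$ say, with
\[V=\sigma G,\quad T=\sigma^2I,\quad a=\tau\geq1/2,\quad\rho=\sigma,\quad\beta=\sigma^2.\]
The free model is Gaussian, and in it $x_0$ has, given $h$, some variance $\tau'\geq\tau-\sigma^2$. Hence $\E D_{\tau'}(S\cap(S-h))\leq3\sigma^{-4}D'$.

By Talagrand's transport inequality there is a function $Q_t$ of $X_t$ which has the free law of $X$ and satisfies $\E|Q_t-X_t|^2\leq CD'$. Run the free equation, which is linear, from $(Q_t,V_t)$ at time $t$ with the same Brownian motion. Let $G_t$ be its velocity at time $1$. Then $G_t\sim\sigma G$, the difference $G_t-V_t$ is a $C\sigma^2$-subgaussian Gaussian vector, and $\E|G_t-V_1|^2\leq CD'$ by the bound for $b$. So $h^*=\int_0^1G_t\,dt$ satisfies
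\[h^*\preceq\sigma G,\qquad\E|h^*|^2\geq\sigma^2m-CD',\]
and $h^*-h$ is $C\sigma^2$-subgaussian. By Lemma \ref{quote}(ii), $\sigma G$ is $h^*$ plus a conditional $\sigma$-cell of second moment at most $CD'$.

Do this $j$ times. The $j$ Gaussians are independent. The differences $h^*-h$ are conditionally subgaussian, so their sum is $C\sqrt j\sigma^2$-subgaussian. The cells are independent given all $h$ and $h^*$. Thus $\sigma_0G$ is the sum of an element of $S-S$, a vector $V_i$ of the required kind with
\[\E|V_i|^2\leq Cj(3\sigma^{-4})^jD=d^{o(1)}D,\]
and, by Lemma \ref{quote}(i), three Gaussians of scale $\sigma_0L^{-1/5}$. Starting from $G=G/2+G/2$, ten rounds with new sets leave boundedly many Gaussians of scale $\sigma\leq L^{-2}$.

\emph{Step 2: from a logarithmic to a polynomial scale.} Let $V$ be a $\sigma$-cell with covariance $\Sigma$, at first $\sigma G$. Apply Lemma \ref{flow} to $(1-2/L)V$ with
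\[a=1/(2L),\quad\rho=L^{-5},\quad\beta=L^{-2}.\]
In the free model $g$ is independent of $X_0,X_1,e_0,e_1$. Hence
\[\E D_{\tau-a}(S\cap(S-h))\leq L^{13}D'.\]
By Lemmata \ref{quote}(iii) and \ref{trunc} we can set $e_i$ to zero with probability at most $L^{-2}$ so that it becomes dominated by $V/L$. Then $h\preceq V$. Since $T^2\leq\sigma^2T$,
\[\E|T\xi|^2\leq\sigma^2\E\langle\Sigma\xi,\xi\rangle\leq C\sigma^2(\tr\Sigma/a+D'/\rho^2).\]
Here the linear part of $\xi$ is handled by the entropy inequality for a quadratic form in a Gaussian vector. By \eqref{sde}, $\E|V_t-V_0|^2\leq CL^{-2}\tr\Sigma+L^{10}D'$ for $t\leq1$, and therefore
\[\tr\Sigma-\E|h|^2\leq CL^{-1}\tr\Sigma+L^{12}D'.\]
By Lemma \ref{quote}(ii) we can write $V$ as $h$ plus a conditional $\sigma$-cell whose second moment is the left side. We repeat the step with this cell.

Take $j$ maximal with $L^{13j}\leq d^{\eps/8}$, so that $j\leq L$. After $j$ steps $\tau$ is still at least $1/2$, and with probability $1-o(1)$ no $e_i$ has been altered. The remaining cell has second moment at most
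\[(C/L)^jm+L^{13j}D\leq md^{-\eps/104+o(1)}\leq mK^{-6}.\qedhere\]
\end{proof}

\section{Finding integer solutions of the system}\label{sec-sol}

Let $C_1$ be the constant of Theorem \ref{capture} for $\delta=\eps/20$. Let $l$ be the largest power of two with $l^{5C_1+9}\leq d^{\eps/4}$, and put
\[\rho_j=d^{-10j}\ (1\leq j\leq7),\quad T=d^{C_1+90},\quad\rho_*=d^{-10}/T,\quad\rho_0=d^{-20}\rho_*.\]

\begin{prop}\label{solve}
There is a $q_0=q_0(\eps,C_0)$ as follows. If the frame and $\mu$ are as in Proposition \ref{reg}, and $[s]$ is partitioned into $q_0$ coprime and $q_0$ covering sets, then \eqref{sys} has a non-trivial solution in $A$.
\end{prop}

Surplus sets can be merged into a coprime set, so we only have to use boundedly many. A \emph{block} is a union of $p$ coprime sets, where $p=p(C_0)$ is large. We reserve one block $J^*$.

On the space $\{\sum\lambda_ix_i=0\}$ modulo constants, the form $\sum\lambda_ix_i^2$ is non-degenerate, indefinite and of dimension at least three. Its zeros are not covered by finitely many hyperplanes. So \eqref{sys} has a real solution with distinct coordinates in $(0,1)$. Choose disjoint intervals $I_i$ around them. It suffices to show that $0\in\Sigma_{[s]}$. Let $r(z)$ be $N^{-|J^*|}$ times the number of representations $z=\sum_{J^*}\lambda_i\phi(x_i)$ with integers $x_i\in NI_i$. By Lemma \ref{circle}, after shrinking the $I_i$ with $i\notin J^*$,
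\begin{equation}\label{lower}
r(-z)\gg N^{-3}\qquad(z\in\Sigma_{[s]\setminus J^*}).
\end{equation}

Let $\Xi=(N^{-3}\Z/\Z)^2$ and let $\int$ denote the average over $\Xi$. Put $\widehat f(\alpha)=\sum f(z)e(\alpha\cdot z)$, $\mathcal{V}=N^3\vol(\rho_1)$ and
\begin{align*}
B_j&=\{z\in\Z^2:\|\psi z\|\leq\rho_j,\ |z_1|\leq\rho_jN,\ |z_2|\leq\rho_jN^2\},\\
E(a,b)&=\{\alpha(\xi)+\beta:\xi\in\Lambda^*,\ |\xi|\leq a,\ |\beta_1|\leq b/N,\ |\beta_2|\leq b/N^2\}.
\end{align*}
We use $E_0=E(d^{80},d^{80})\cap\Xi$, $E^*=E(2d^3/\rho_*,1)$ and $W_\Gamma=(\langle\Gamma\rangle+E(T/d,T/d))\cap\Xi$. By Lemma \ref{poisson}(iii), adding boundedly many copies of $B_{j+1}$ enlarges $B_j$ by a factor at most $2$. Convolve the uniform measure on $B_j+B_6$ with the Gaussian of width $\rho_7$ from Lemma \ref{poisson}(iv). For $j\leq5$ this gives a probability measure $\beta_j$ with
\begin{equation}\label{major}
1_{B_j}/|B_j|\leq4\beta_j,\qquad|\widehat{\beta_j}|\leq e^{-d^5}\text{ on }\Xi\setminus E_0.
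\end{equation}

Each covering set $J$ gives a \emph{flat} measure $\nu$ on $\Sigma_J$: take $v$ uniform in the ball of radius $\rho_1$, and pick $z\in\Sigma_J$ with $\|\psi z-\sum_J\lambda_it-v\|\leq\rho_0$. For fixed $k$ and all $\alpha_0$,
\begin{equation}\label{flat}
\int_{\alpha_0+kE^*}|\widehat\nu|^2\ll1/\mathcal{V}.
\end{equation}
To see this let $f(z)=N^{-3}e^{-z_1^2/N^2-z_2^2/N^4}\Theta_\rho(\psi z)$ with $\rho=\rho_*/d^4$, in the notation of Appendix \ref{AppA}. Then $\widehat f\geq0$ everywhere and $\widehat f\gg1$ on $kE^*$. So the integral is $\ll N^{-3}\sup(\psi_*\nu*\Theta_\rho)$. As $\rho_0\leq d^{-16}\rho$, the supremum is $\ll1/\vol(\rho_1)$.

For each index $i$ in a coprime set draw an independent sample from $\mu$, with coordinates $\theta_i$ and $y_i$. Restrict the law of $\mu$ given $y=y_i$ to $\{x\in NI_i,\ |g|\leq d^3\}$, and let $\nu_i$ be its image under $\lambda_i\phi(x)$. For a block $J$ let $\nu_J$ be the convolution of its $\nu_i$. Define $\omega_i$ in the same way from $\omega$, without the restriction on $g$.

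\begin{lem}\label{sieve}
Let $J$ be a block, $\nu$ a flat measure and $\Gamma\subset\Xi$ a fixed set with $|\Gamma|\leq d^3/2$. Then
\[\E\int_{W_\Gamma}|\widehat\nu|^2|\widehat{\nu_J}|^{1/2}\ll e^{O(\eta|\Gamma|)}/\mathcal{V}.\]
If $\eta|\Gamma|=o(1)$, then $\sup_{W_\Gamma}|\widehat{\nu_i}-\widehat{\omega_i}|=o(1)$ with probability $1-o(1)$. In particular $\nu_J$ has mass $\gg1$ with probability $1-o(1)$.
\end{lem}

\begin{proof}
Fix $i$. Take the refinement with the characters $\lambda_i\Gamma$, $(1/(4N),0)$, $(0,1/(4N^2))$ and with $M=d^{-9}I$, and put $w=\zeta+\rho_*g'$. The last two characters do not wrap around the circle. So for each $\alpha\in\lambda_iW_\Gamma$ there is a unimodular function $\chi_\alpha(w)$ which equals $e(\alpha\cdot\phi(x)+\ell_\alpha(g'))$ outside an event of probability $e^{-R}$, where $\ell_\alpha$ is a linear form of norm $O(1/d)$. Also $\E_\mu|g|^2\ll d^2$ by Proposition \ref{reg}(a). The second assertion follows from \eqref{reg2} for the law $\mu$ and Pinsker's inequality.

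Define $a_i$ by $a_i(\lambda_i\alpha)=\E|\widehat{\nu_i}(\alpha)|$. Let $\alpha_1,\ldots,\alpha_k\in\lambda_iW_\Gamma$ have $a_i\geq\tau$ and no differences in $E^*$. We claim that
\begin{equation}\label{count}
k\ll\tau^{-C}e^{C\eta|\Gamma|}.
\end{equation}
This is trivial for $\tau\leq1/N$. Otherwise put $F=k^{-1}\sum c_j(y)\chi_{\alpha_j}(w)$. Suitable phases $c_j$ give $\E_\mu|F|\geq\tau/2$, so the event $|F|\geq\tau/4$ has $\mu$-probability at least $\tau/4$.

Under $\omega$, given any $y$, the correlation of $\chi_{\alpha}$ and $\chi_{\alpha'}$ is $\ll Q(\alpha-\alpha')^{-c}$ by \eqref{decay}. For $Q<N$ the set $\{Q(\alpha)\leq Q\}$ is a union of $O(Q^5)$ sets whose differences lie in $E^*$. Since $k\leq N^6$, we get $\E_\omega[|F|^2|y]\ll k^{-c}$. Apply \eqref{reg2} to $\mu$ conditioned on the event. This gives
\[\log(\tau^2k^c)\leq\eta(|\Gamma|+4)+C_0\log(4/\tau)+O(1),\]
and \eqref{count} follows.

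For a coprime set, the classes of the $\lambda_i\alpha$ modulo $E^*$ confine $\alpha$ to a translate of a bounded multiple of $E^*$. Split the range of each $a_i$ dyadically and use \eqref{count} and \eqref{flat}. For large $p$ we find that $\int_{W_\Gamma}|\widehat\nu|^2\prod a_i(\lambda_i\alpha)^{p/2}\ll e^{O(\eta|\Gamma|)}/\mathcal{V}$, the product being over the coprime set. H\"older's inequality over the $p$ sets completes the proof.
\end{proof}

The next lemma manufactures many summands. It alternates the sifting of Kelley and Meka \cite{KM} with the sampling of Croot and Sisask \cite{CS}. Sifting is also iterated in \cite{Rag2}.

\begin{lem}\label{chain}
Let $\Delta\geq1$ and $F\geq0$. Suppose that $F(x-x')=\E f(x)g(x')$ for $x\in\Z^2$ and $x'\in B_2$, with random functions $0\leq f,g\leq e^{2\Delta}$. Let $X,X'$ be independent with densities at most $e^\Delta$ relative to the uniform measure on $B_2$, and put $\tau=\E F(X-X')$. If $\tau\geq e^{C(l+\Delta/l)}$, there are uniform measures $\sigma_1,\ldots,\sigma_l$ on subsets of $B_3$ of density at least $e^{-Cl^4\Delta}$ with
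\[\sup F*\sigma_1*\cdots*\sigma_l\geq\tau e^{-C(l+\Delta/l)}.\]
\end{lem}

\begin{proof}
We perform $l$ rounds, in each of which $\tau\geq1$. Weight the pair $(f,g)$ by $\E f(X)\,\E g(X')$, and reweight $X$ by $f$ and $X'$ by $g$. The weight is below $\tau/4$ with probability at most $1/4$, and $F(X-X')<\tau/8$ with probability at most $1/8$. So for some pair the densities grow by a factor at most $4e^{4\Delta}$, and $X-X'\in W=\{F\geq\tau/8\}$ with probability at least $1/2$. In all rounds the densities are thus at most $e^D$ with $D=Cl\Delta$.

Sample $k=l^3$ independent values $x_j'$ of $X'$. Call $x$ a \emph{hit} if $x-x_j'\in W$ for at least $k/4$ indices $j$. Call it \emph{bad} if $\PP(x-X'\in W)<ce^{-4D/k}$. With probability at least $1/6$ the sample makes $X$ a hit with probability at least $1/6$. A bad $x$ is a hit with probability at most $2^kc^{k/4}e^{-D}$. Hence, with probability at least $1/10$, the sample also has at most $e^{-D}|B_2|/12$ bad hits in $B_2+2B_3$. Call such samples good.

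There are at least $e^{-kD}|B_2|^k/10$ good samples. By averaging there are a vector $\uv$ and a set $S\subset B_3$ of density at least $e^{-CkD}$ such that $\uv+(z,\ldots,z)$ is good for all $z\in S$. Fix $z_0\in S$. For $z\in S$ the point $X+z_0-z$ is a hit for the sample of $z_0$ with probability at least $1/6$. So it is not bad with probability at least $1/12$, and
\[\E F(X-X'+z_0-z)\geq c\tau e^{-4D/k}.\]
Replace $F$ by its average over these shifts, which has the same form, and repeat.
\end{proof}

For a union $J$ of our sets put $c_J=\sum\lamb_it+\sum\lambda_iy_i$, where the first sum is over $J$ and the second over its indices in coprime sets. We call $J$ \emph{$\Delta$-thick} if, with probability $1-o(1)$, there is a set $S\subset\Sigma_J$, depending only on these $y_i$, which has density at least $e^{-\Delta}$ in a translate of $B_2$ and satisfies $\|\psi z-c_J\|\ll\rho_1$ for $z\in S$.

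\begin{lem}\label{thick}
A union of boundedly many blocks and covering sets is $l^2$-thick. The bound depends only on $\eps$.
\end{lem}

\begin{proof}
The empty set is $d^2$-thick, with $S=\{0\}$. So let $l^2\leq\Delta\leq d^2$. It suffices to show that two $\Delta$-thick sets, a block $J$ and a covering set together are $O(\Delta/\sqrt l)$-thick.

Fix the uniform measures $\sigma,\sigma'$ on the two sets $S$, translated into $B_2$, and put $\varphi=\nu*\nu_J*\sigma$. By Lemma \ref{poisson}(iii) we have $\varphi\leq d^Ce^\Delta/\mathcal{V}$, and $\operatorname{supp}\varphi+2B_2$ has $O(\mathcal{V})$ elements. So
\[F(z)=\mathcal{V}\,\E\sum_{z'}\varphi(z+z')\varphi(z')\]
has the form required in Lemma \ref{chain}. Moreover $\widehat F\geq0$ and $\int\widehat F\leq e^{4\Delta}$. For $X,X'\sim\sigma'$ we have $\tau=\mathcal{V}\,\E\|\varphi*\sigma'\|_2^2$. We claim that $\log\tau\leq O(\Delta/\sqrt l)$.

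We may assume that Lemma \ref{chain} applies. By Fourier inversion and H\"older's inequality, one of its measures $\sigma''$ has $\int\widehat F|\widehat{\sigma''}|^l\geq\tau e^{-C\Delta/l}\geq2$. So the set where $|\widehat{\sigma''}|\geq e^{-5\Delta/l}$ has $\widehat F$-mass at least $\tau e^{-C\Delta/l}/2$. Let $\xi,\xi_1,\ldots,\xi_m$ be drawn from this set with weight $\widehat F$, where $m=l^5$. For independent $z,z'\sim\sigma''$ the real number $\E_\xi e(\xi\cdot(z-z'))$ has mean at least $e^{-10\Delta/l}$. Take its $m$-th moment and use \eqref{major}. This gives
\[\E|\widehat{\beta_3}(\xi_1+\ldots+\xi_m)|^2\geq e^{-Cl^4\Delta},\qquad\text{so}\qquad\PP(\xi_1+\ldots+\xi_m\in E_0)\geq e^{-Cl^4\Delta}/2.\]
Theorem \ref{capture} now yields a set $\Gamma$ with $\eta|\Gamma|\leq\Delta/l$ and
\[\int_{W_\Gamma}\widehat F\geq\tau e^{-C\Delta/\sqrt l}.\]
The set $\Gamma$ does not depend on the $y_i$ with $i\in J$. By Lemma \ref{sieve} the left side is at most $e^{O(\Delta/l)}$, and the claim follows.

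With probability $1-o(1)$ the support of $\varphi*\sigma'$ therefore has at least $e^{-O(\Delta/\sqrt l)}\mathcal{V}$ elements. Average over the $O(\mathcal{V})$ translates of $B_2$ which meet it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solve}]
Put $\Delta=l^2$, take six disjoint $\Delta$-thick sets, and fix their sets $S_1,\ldots,S_6$. The loss in Sanders's argument \cite{San} is now affordable.

By averaging there is a set $S\subset B_3$ of density $\gg e^{-4\Delta}$ such that $S_1,S_2$ contain translates of $S$, and $S_3,S_4$ contain translates of $-S$. Thus $z_0+2S-2S\subset S_1+\ldots+S_4$ for some $z_0$. Let $S'\subset S$ have density $\gg e^{-4\Delta}$ in a translate of $B_4$. The average of $1_{S+S'}(z+z')$ over $z'\in S'$ equals $1$ for $z\in S$. Apply the Croot--Sisask lemma \cite[Lemma 4.3]{San} to this function, with exponent $C\Delta$, accuracy $c/\Delta$ and shifts from $B_5$. It gives a set $X\ni0$, of density at least $e^{-C\Delta^4}$ in a translate of $B_5$, with $(10\Delta)X\subset2S-2S$. Let $\sigma_X,\sigma_5,\sigma_6$ be the uniform measures on $X,S_5,S_6$.

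Let $\Gamma$ be a maximal subset of $\{|\widehat{\sigma_X}|\geq1/2\}$ with no non-trivial $\{0,\pm1\}$-combination in $E_0$. By \eqref{major}, Riesz products over at most $d^4$ elements of $\Gamma$ have $\beta_5$-mean at most $2$. Chang's argument \cite{Cha} therefore gives $|\Gamma|\ll\Delta^4$. So $\eta|\Gamma|=o(1)$, and $|\widehat{\sigma_X}|<1/2$ outside $W_\Gamma$.

Take two further flat measures $\nu,\nu'$ and put
\[\varphi=\delta_{z_0+z_1}*\sigma_X^{*10\Delta}*\sigma_5*\sigma_6*\nu*\nu',\qquad c^*=\sum_{i\in J^*}\lambda_i\Big(t+\frac{y_i}{1+\rho_*^2}\Big),\]
where $z_1$ comes from a last covering set. Then $\varphi$ is supported on $\Sigma_{[s]\setminus J^*}$. The sum of $\lambda_i(\theta_i-\E_\mu\theta)$ over all coprime sets is $C_0\|\lambda\|$-subgaussian, and with probability $1-o(1)$ it differs from $\sum\lambda_iy_i$ by $o(1)$. The multiples of $t$ cancel by condition (i). So with probability $1-o(1)$ we can choose $z_1$ such that, under $\varphi$,
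\begin{equation}\label{centre}
\psi z+c^*=v+v'+O(\rho_2),
\end{equation}
where $v,v'$ are the uniform vectors behind $\nu,\nu'$. Up to $O(\rho_0)$, the error term is independent of $v$ and $v'$.

We compare $\nu_{J^*}$ with $f(z)=r(z)\Theta_\rho(\psi z-c^*)$, where $\rho^2=\sum_{J^*}\lambda_i^2\rho_*^2/(1+\rho_*^2)$. By \eqref{lower} and \eqref{centre} we have $\varphi*f(0)\gg1/\mathcal{V}$. It remains to prove that, with probability $1-o(1)$,
\begin{equation}\label{final}
\int|\widehat\varphi|\,|\widehat{\nu_{J^*}}-\widehat f|=o(1/\mathcal{V}),
\end{equation}
since then $\varphi*\nu_{J^*}(0)>0$.

By \eqref{expand} and \eqref{prod} we have $|\widehat f|\ll Q(\alpha)^{-cp}$. By the Cauchy--Schwarz inequality, the part of \eqref{final} outside $W_\Gamma$ is $\ll2^{-10\Delta}e^{2\Delta}/\mathcal{V}$. The integrals of $|\widehat\nu\widehat{\nu'}|\,|\widehat{\nu_{J^*}}|^{1/2}$ and $|\widehat\nu\widehat{\nu'}|\,|\widehat f|^{1/2}$ over $W_\Gamma$ have mean $O(1/\mathcal{V})$, by Lemma \ref{sieve} and \eqref{flat}. So it suffices to show that $\widehat{\nu_{J^*}}-\widehat f=o(1)$ on $W_\Gamma$. By Lemma \ref{sieve} we may replace $\nu_i$ by $\omega_i$.

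Expand each $\widehat{\omega_i}(\alpha)$ by \eqref{expand} as a sum over $\xi_i\in\Lambda^*$. The terms of the product with $\xi_i=\lambda_i\xi$ for all $i$ add up to $(1+o(1))\widehat f(\alpha)$. Suppose that $\hgt(\alpha+\alpha(\xi))\leq d$ for some $|\xi|\leq\sqrt R$. By Lemma \ref{poisson}(i), all terms other than $\xi_i=\lambda_i\xi$ then contribute $o(1)$. If there is no such $\xi$, then $\widehat f(\alpha)=o(1)$. In that case $\prod Q(\lambda_i\alpha)\gg d$ over any coprime set, so the product of the $\widehat{\omega_i}(\alpha)$ is $o(1)$ too. This proves \eqref{final}.
\end{proof}

\appendix

\section{Estimates for exponential sums}\label{AppA}

For an interval $I\subset[0,1]$ let $S_I(\alpha)=N^{-1}\sum_{x\in NI}e(\alpha\cdot\phi(x))$. The standard estimates for quadratic Weyl sums (see \cite[Appendix A]{Keil}) give
\[S_I(\alpha)\ll\min(\hgt(\alpha),N)^{-c}\]
with an absolute $c>0$. For a coprime set we have $\hgt(\alpha)\ll\prod\hgt(\lambda_i\alpha)$. So for a union $J$ of $p$ coprime sets
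\begin{equation}\label{prod}
\prod_{i\in J}S_{I_i}(\lambda_i\alpha)\ll\min(\hgt(\alpha),N)^{-cp}.
\end{equation}

\begin{lem}\label{circle}
Let $p$ exceed an absolute constant, and let $u_i$ be distinct interior points of the $I_i$, $i\in J^*$. Then $r(z)\gg N^{-3}$ whenever $(z_1/N,2z_2/N^2)$ is in a fixed small neighbourhood of $\sum_{J^*}\lambda_i(u_i,u_i^2)$.
\end{lem}

\begin{proof}
By \eqref{prod}, heights above $Q$ contribute $O(N^{-3}/Q)$ to the Fourier integral for $r(z)$, for each fixed $Q$. Hence $N^3r(z)=\mathfrak{S}\mathfrak{J}+o(1)$, with the usual singular series and integral. The latter is the continuous density of the image of Lebesgue measure on $\prod I_i$ under $\sum\lambda_i(u_i,u_i^2/2)$. It is positive near the given point, because the map is a submersion there.

The set $\phi(\Z)$ contains $0$ and generates $\Z^2$. So the normalised complete sum at a point of order $q>1$ has modulus less than $1$, and hence at most $q^{-c}$. As in \eqref{prod}, we get $|\mathfrak{S}-1|\leq\sum_{q\geq2}q^{2-cp}\leq1/2$.
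\end{proof}

Now take a frame with the properties in Proposition \ref{reg}(a) and (b), and let $d^{-C}\leq\rho\leq1$. Let $\Theta_\rho$ be the density of $\rho G$ on $\R^n/\Lambda$ with respect to Haar probability. Then
\begin{equation}\label{expand}
\frac1N\sum_{x\in NI}\Theta_\rho(\psi\phi(x)-u)e(\alpha\cdot\phi(x))=\sum_{\xi\in\Lambda^*}e^{-2\pi^2\rho^2|\xi|^2}e(-\langle\xi,u\rangle)S_I(\alpha+\alpha(\xi)).
\end{equation}
There are at most $(3j)^ne^{d^2}$ dual vectors of length at most $jR^2$. So the terms with $|\xi|>d^3/(2\rho)$ contribute at most $e^{-d^5}$. Put
\[Q(\alpha)=\min\big(N,\ \min_{|\xi|\leq d^3/\rho_*}\hgt(\alpha+\alpha(\xi))\big).\]

\begin{lem}\label{poisson}
(i) For each $\alpha$ and $Q\geq1$, at most $Q^{2/L^2}$ vectors with $|\xi|\leq R/2$ have $\hgt(\alpha+\alpha(\xi))\leq Q$. All terms of \eqref{expand} except one of least height contribute $O(e^{-cL^2})$ in total. Uniformly in $y$,
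\begin{equation}\label{decay}
\E_\omega[1_{NI}(x)e(\alpha\cdot\phi(x))\,|\,y]\ll Q(\alpha)^{-c}.
\end{equation}

(ii) Take a Gaussian weight in $\theta$ with any centre and with all widths in $[d^{-C},1]$. Its sum over all pairs $(x,\theta)$ occurring in $\Omega$ is $(1+O(d^{-20}))N/\det\Lambda$ times its integral. Under this weight $x/N$ is asymptotically uniform.

(iii) In a box of sides $hN$ and $hN^2$ with $h\geq d^{-C}$, the number of $z\in\Z^2$ with $\|\psi z-u\|\leq\rho$ is $(1+o(1))h^2N^3\vol(\rho)$.

(iv) The probability measure with weight $\Theta_{\rho_7}(\psi z)e^{-(z_1^2/N^2+z_2^2/N^4)/\rho_7^2}$ gives mass $1-o(1)$ to $B_6$. Its Fourier transform is at most $e^{-d^5}$ outside $E(d^{80},d^{80})$.
\end{lem}

\begin{proof}
For (i) apply (b) to differences and sum over dyadic heights. For $\alpha=0$ or $\alpha=(j/N,0)$ with $j$ fixed, the exceptional term is $\xi=0$. This gives (ii), since \eqref{expand} holds equally for anisotropic Gaussians. The weight of $\omega$ given $y$ is a Gaussian with variance $\rho_*^2/(1+\rho_*^2)$ and centre $y/(1+\rho_*^2)$, which gives \eqref{decay}.

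For (iii) replace the sum over $x$ by a Gaussian average over $z$ with widths $d^{-C}N$ and $d^{-C}N^2$. Its Fourier transform is at most $d^{O(1)}/\hgt(\alpha)$, so again only $\xi=0$ matters. Now integrate the two centres over a slightly larger or smaller box and ball. The Gaussian tails are negligible, as $\vol(\rho)\geq e^{-d^2}$. Part (iv) follows from the same Poisson summation and the bound for the tail in \eqref{expand}.
\end{proof}

\section{From density increments to a regular frame}\label{AppB}

We prove Proposition \ref{reg} by making all increments at once, through a minimisation. We need one fact about entropy.

\begin{lem}\label{sparse}
If $Y,Z$ are independent finitely valued variables in an abelian group and $\delta=\PP(Z\neq0)\leq1/4$, then $\HH(Y)\leq CL\,\II(Y;Y+Z)+d^{-4}\delta$.
\end{lem}

\begin{proof}
Let $p,p'$ be the laws of $Y$ and $Y+Z$. Let $y_0$ be a most likely value of $Y$, and $v=1-p(y_0)$. For $y\neq y_0$ we have $p'(y)\leq5/8$, while $\PP(Y+Z=y|Y=y)\geq3/4$. Hence
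\[\II(Y;Y+Z)\geq c\sum_{y\neq y_0}p(y)\log\frac1{p'(y)}\geq c'v.\]
By the log-sum inequality, $\HH(Y)$ exceeds this sum by at most $v+v\log(1+\delta/v)\leq CLv+d^{-4}\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
For a frame put $\varkappa=\log\det\Lambda+3nL^2$; note that $\det\Lambda\geq1$. For a law $\nu$ on $\Omega\cap\{x\in A\}$ define
\begin{multline*}
\mathcal{E}(\nu)=\DD_{\nu\|\omega}+\DD_{\nu\|\omega}(\cdot|y)+\sum_{\rho\in\mathcal{R}}\DD_{\nu\|\omega}(\cdot|\theta+\rho G)\\
+d^{-20}\E_\nu|\theta|^2+\eta L^{-10}\big(L^7\varkappa+\log(N_0/N)\big).
\end{multline*}
Let $\mathcal{E}_0$ be the infimum over all frames and laws, and put $b=|\mathcal{R}|+2$. The frame with $n=0$ and $N=N_0$ shows that $\mathcal{E}_0\leq bd$. Fix a frame and a law $\nu_0$ with $\mathcal{E}(\nu_0)\leq\mathcal{E}_0+d^{-10}$.

In this frame $\mathcal{E}(\nu)$ is $b\,\DD_{\nu\|\omega}$, plus an affine function, minus the relative entropies of the observations $y$ and $\theta+\rho G$. Replace the latter by their tangents at $\nu_0$. This gives a majorant of $\mathcal{E}$, and we let $\mu$ be the Gibbs measure which minimises it. Then
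\begin{equation}\label{gibbs}
\mathcal{E}(\nu)\leq\mathcal{E}_0+d^{-10}+b\,\DD_{\nu\|\mu}\qquad\text{for all }\nu.
\end{equation}
This proves (a), except for the number of dual vectors, which is bounded below.

\emph{Proof of (d).} Extend the sample space by standard Gaussians $G''$ and $g'$ of the dimension of $\zeta$, and condition on $\zeta-G''$. The vector $(\theta,G'')$ is then confined to a translate of the space $H=\{(v,v',Mv):v\in\R^n,v'\in\R^k\}$. Condition also on the component of $(g,g')$ orthogonal to $H$. Under $\omega$, the projections of $(\theta,G'')$ and $(g,g')$ to $H$ now have, together with $x$, the reference law of a new frame. Its lattice is $\{(v,v',Mv):v\in\Lambda,v'\in R\Z^k\}$, so $\varkappa$ grows by at most $4L^2r$.

The new observations, together with the conditioning, determine or simulate the old ones and also $\zeta+\rho_*g'$ or $\zeta+\rho G'$. Start from a law $\nu$ of $(x,\theta,g,g')$. By the chain rule and \eqref{gibbs}, the average of $\mathcal{E}$ over the new frames is at most
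\[\mathcal{E}_0+\eta r+b\,\DD_{\nu\|\mu}-\DD_{\nu\|\omega}(\zeta+\rho_*g'|y)-\sum_{\rho\in\mathcal{R}}\DD_{\nu\|\omega}(\zeta+\rho G'|\theta+\rho G).\]
It is also at least $\mathcal{E}_0$. This gives \eqref{reg1} and \eqref{reg2}.

\emph{Proof of (b).} Let $\mathcal{T}$ be a set of at least two dual vectors of length at most $R^2$. Let $F$ be its span, with a basis $\xi_1,\ldots,\xi_j\in\mathcal{T}$, and put $u=3jL^2-\log\det(\Lambda^*\cap F)$. By Hadamard's inequality $u\geq L^2$, and the index $I$ of $\sum\Z\xi_i$ in $\Lambda^*\cap F$ is at most $e^u$. By a volume comparison $|\mathcal{T}|\leq e^u$. The lattice $\Lambda\cap F^\perp$ has parameter $\varkappa-u\geq0$. So $|\mathcal{T}|\leq e^\varkappa$, which completes (a).

Suppose that each $\xi\in\mathcal{T}$ has $\alpha(\xi)\in q^{-1}\Z^2+\beta(\xi)$ with $|\beta_1|\leq B/N$ and $|\beta_2|\leq B/N^2$, where $B\geq1$. We claim that
\begin{equation}\label{drop}
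\log(qB)>L^6\log|\mathcal{T}|.
\end{equation}
Split $[N]$ into progressions of difference $2qI$, diameter at most $e^{-2u}N/B$ and length at least $ce^{-3u}N/(qB)$. On the progression starting at $x_0$ define $v(x)\in F$ by
\[\langle\xi_i,v(x)\rangle=\beta(\xi_i)\cdot(\phi(x)-\phi(x_0)).\]
By Cramer's rule $|v(x)|\leq Ce^{-u}\leq C/R$. Since $qI$ divides $\phi(x)-\phi(x_0)$, the $F$-component of $\theta$ is $v_0+v(x)$, where $v_0$ lies in a discrete set independent of $x$.

Condition on the progression, on $v_0$ and on the $F$-component of $y$. On average this increases none of the relative entropies in $\mathcal{E}(\mu)$. Then discard the $F$-components. We obtain a frame with lattice $\Lambda\cap F^\perp$. As $|v(x)|\leq C/R$ and $\E_\mu(|\theta|+|g|)\leq d^C$, the change of the Gaussian weights and the loss of observations cost at most $d^C/R$. So on average $\mathcal{E}$ changes by at most
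\[d^C/R+\eta L^{-10}\big(-L^7u+\log(qB)+3u+C\big).\]
This is below $-d^{-10}$ if \eqref{drop} fails, which is impossible.

Now suppose that (b) fails. Let $\xi$ be uniform on the vectors in question, with $\alpha(\xi)=a/q+\beta$ of height at most $Q$ and $a/q$ in lowest terms. We may assume $2\leq Q\leq N^{1/10}$, and $H=\HH(\xi)\geq\max(\log2,L^{-2}\log Q)$. For a power of two $m$, let $q_m$ be the least common multiple of the prime powers which divide $q$ with probability greater than $1/m$. Then $q_1=1$ and $q_m\leq Q^m$. Each prime divides the order of $A_m=q_ma/q\in\T^2$ with probability at most $1/m$. Let $m_0$ be the largest power of two with $Q^{m_0}\leq N^{1/10}$. Then
\[H=\HH(\xi|A_1)+\sum_{m<m_0}\HH(A_m|A_{2m})+\HH(A_{m_0}),\]
so one of the terms is at least $H/(4L)$. If it is the first, differences of vectors with the same $A_1$ contradict \eqref{drop}.

Otherwise consider a sum of $m$ independent copies of $A_m$, each conditioned on its own $A_{2m}$ if $m<m_0$. Let $Z$ be a sum of at most $m/8$ copies and $Y$ one more copy. Reveal their $p$-components one prime at a time. By the chain rule,
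\[\HH(Y+Z)-\HH(Z)\geq\sum_p\II(Y_p;Y_p+Z_p\,|\,Y_{<p},Z_{<p}).\]
With probability at least $1/2$ we have $\PP(Z_p\neq0|Z_{<p})\leq1/4$, and $\sum_p\PP(Z_p\neq0)\leq d^2$. By Lemma \ref{sparse} the right side is at least $cH/L^2$. So the sum of $m$ copies has entropy at least $cmH/L^2$.

Since $Q^m\leq N^{1/10}$, sums $\xi_1+\ldots+\xi_m$ with different rational parts are different vectors. If $m=m_0$, we get $N^{c/L^4}$ dual vectors of length at most $R^2$, contrary to (a). If $m<m_0$, fix suitable values of the copies of $A_{2m}$. Differences of the sums then form a set $\mathcal{T}$ with $\log|\mathcal{T}|\geq cm\log Q/L^4$, denominator $q_{2m}\leq Q^{2m}$ and $B=2mQ$. This contradicts \eqref{drop}.

\emph{Proof of (c).} Given $\nu$, move the centre of the frame by $v=\E_\nu\theta$. By Lemma \ref{poisson}(ii) we may compute with exact Gaussian normalisations, up to $O(d^{-20})$. The first term of $\mathcal{E}$ falls by $|v|^2/2$. The second grows by at most $\rho_*|v|\,|\E_\nu g|$, where $|\E_\nu g|^2\leq2\mathcal{E}(\nu)$. The others do not grow. By \eqref{gibbs},
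\[|\E_\nu\theta|^2\leq Cb\,(\DD_{\nu\|\mu}+d^{-10}).\]
For $\nu=\mu$ this bounds the mean. By the Gibbs variational formula it also gives $\log\E_\mu e^{\langle u,\theta\rangle}\leq Cb|u|^2+d^{-10}$ for all $u$. So all one-dimensional marginals have subgaussian tails, and (c) follows.
\end{proof}

\end{document}
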